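\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Roman{THM}}
\newtheorem{RTHM}{Theorem}
\renewcommand{\theRTHM}{\Alph{RTHM}}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}_{\rm K3}}
\newcommand{\Mbar}{\overline{\mathcal{M}_{\rm K3}}^{\rm Sat}}
\newcommand{\F}{\mathcal{F}_{2d}}
\newcommand{\Fbar}{\overline{\mathcal{F}_{2d}}^{\rm Sat}}
\newcommand{\Gr}{\mathrm{Gr}_3^+}
\newcommand{\dGH}{d_{\rm GH}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Collapsing K3 Surfaces and Satake Compactifications:\\
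a Short Proof via Uniform Continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Odaka and Oshima attached a compact metric space to every point of a Satake compactification of the moduli space of Ricci-flat K3 surfaces. Their main theorem says that this assignment is Gromov-Hausdorff continuous on large parts of the compactification. Ouyang and Tian later proved continuity everywhere, using the classification of collapsed hyperK\"ahler limits.

We give a short proof of continuity everywhere. The main observation is that the Ricci-flat K3 surface of diameter one depends on its period in a \emph{uniformly} H\"older way, however collapsed it is. This reduces every degeneration to one fixed elliptic K3 surface or to flat tori. Beyond the existence of the metrics, no estimate for the Monge-Amp\`ere equation is needed. Nor do we use gluing, the structure theory of collapsed manifolds, or geometric invariant theory.
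\end{abstract}

\section{Introduction}

\subsection{Background}

Let $\M$ be the moduli space of Ricci-flat K\"ahler K3 surfaces up to scale and hyperK\"ahler rotation, and let $\F$ be that of polarized K3 surfaces of degree $2d$. ADE singularities are allowed in both. These are locally symmetric spaces, and we write $\Mbar$ and $\Fbar$ for their Satake compactifications for the adjoint representation. Odaka and Oshima \cite{OO} defined explicit \emph{geometric realization maps}
\[
\Phi\colon\Mbar\to{\it CMet}_1,\qquad \Phi_{\rm alg}\colon\Fbar\to{\it CMet}_1,
\]
where ${\it CMet}_1$ is the space of compact metric spaces of diameter one, with the Gromov-Hausdorff distance $\dGH$. The maps and the boundary strata are recalled in \S\ref{boundary} and \S\ref{alg}. The main theorem of \cite{OO} is the following.

\begin{RTHM}[{\cite[Theorem V]{OO}}]\label{A}
\begin{enumerate}
\item $\Phi_{\rm alg}$ is continuous away from the finitely many zero-dimensional strata $\F(p)$.
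\item $\Phi$ is continuous when restricted to $\M\cup\M(a)$, and also when restricted to the closure of the $36$-dimensional stratum $\M(a)$.
\end{enumerate}
\end{RTHM}

It implies the K3 case of the conjecture of Kontsevich-Soibelman \cite{KS}, Gross-Wilson \cite{GW} and Todorov on maximal degenerations.

We know of two earlier proofs. The original one makes the a priori estimates of \cite{Tos,GTZ1,GTZ2} uniform over families of elliptic K3 surfaces which acquire ADE singularities. It treats the closure of $\M(a)$ separately, through the GIT moduli of Weierstrass models and estimates of elliptic integrals.

Ouyang and Tian \cite{OT} proved that $\Phi$ and $\Phi_{\rm alg}$ are continuous everywhere, as predicted in \cite[Conjecture III]{OO}. They start from the classification of collapsed limits by Sun-Zhang \cite{SZ} and Ouyang \cite{Ouy}, and recover the periods from the collapsing geometry. They also use the GIT moduli, on which they simplify the analysis of \cite{OO}.

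\subsection{Outline of this paper}

Our approach is to compare Ricci-flat metrics with \emph{each other}. A point of $\M$ is represented by a positive definite $3$-plane $P$ in the second cohomology. Let $\dist$ be the invariant distance on the symmetric space of such planes.

\begin{THM}[=Theorem \ref{holder}]\label{I}
For all positive definite $3$-planes $P$ and $P'$,
\[
\dGH(\Phi(P),\Phi(P'))\le 48\,\dist(P,P')^{1/9}.
\]
\end{THM}

The reason is as follows. Two Ricci-flat K\"ahler forms of equal volume on one complex surface have the same volume form. Their intersection number therefore controls their mean relative distortion, and the segment inequality turns this into control of distances. By hyperK\"ahler rotation, three such comparisons connect any two planes.

Theorem \ref{I} allows us to replace a divergent sequence of periods by any sequence asymptotic to it. Towards $\M(a)$, we can then keep the complex structure \emph{fixed}. This case is settled in \S\ref{adiabatic} by two intersection numbers. Towards all other strata but one, we can use flat Kummer orbifolds. Towards the last stratum, which is a point, we stay at bounded distance from flat Kummer orbifolds, and \S\ref{segment} shows that this is enough.

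\begin{THM}[=Theorems \ref{main}, \ref{mainalg}]\label{II}
The maps $\Phi$ and $\Phi_{\rm alg}$ are continuous on the whole of $\Mbar$ and $\Fbar$. In particular, Theorem \ref{A} holds.
\end{THM}

The statement of Theorem \ref{II} is that of \cite{OT}. To our knowledge, Theorem \ref{I} and the resulting proof are new. From \cite{OO} we need only the definitions. The inputs are the classical theory of K3 surfaces, reduction theory, volume comparison and the Abresch-Gromoll inequality.

Several of our devices come from earlier work. The closest is Li-Tosatti \cite{LT}, where a cohomological bound on a trace is fed into the segment inequality of Cheeger-Colding \cite{CC} to bound diameters. Averaging lengths over a family of paths goes back to \cite[Lemma 1.3]{DPS}, and is applied to Calabi-Yau metrics in \cite{RZ}, among others. Forcing convergence by near equality in the arithmetic-geometric mean inequality is a familiar argument (cf.\ \cite{CT}). Anderson \cite{And} studied $\dist$ as the $L^2$ distance between Einstein metrics. The Kummer computations in \S\ref{kummer} follow the idea of \cite[\S6.3.3]{OO}.

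\section{Setting}

\subsection{Moduli of K\"ahler K3 surfaces}

Let $\Lambda$ be the K3 lattice and $\Gr$ the space of positive definite $3$-planes in $\Lambda_\R$. Then $\M=O(\Lambda)\backslash\Gr$. Direct sums below are orthogonal.

Let $X$ be a smooth marked K3 surface with holomorphic $2$-form $\Omega$. Its \emph{period plane} is spanned by $[\mathrm{Re}\,\Omega]$ and $[\mathrm{Im}\,\Omega]$. A class is \emph{nef} if it lies in the closure of the K\"ahler cone. We write $m$ for the probability measure proportional to $\Omega\wedge\bar\Omega$.

\begin{Fac}[{\cite{Yau,KT}, \cite[Chapters 7, 8]{Huy}}]\label{K3}
Write $P\in\Gr$ as $W\oplus\R\kappa$ with $\kappa^2=1$.
\begin{enumerate}
\item There is a smooth marked K3 surface $X$ with period plane $W$ on which $\kappa$ is nef. A class in the positive cone is nef if and only if it is nonnegative on all $(-2)$-curves.
\item The contraction of the $(-2)$-curves orthogonal to $\kappa$ carries a unique Ricci-flat orbifold K\"ahler form $\omega$ in the class $\kappa$. It satisfies $\omega^2=m$.
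\item The resulting Riemannian orbifold $X_P$ depends only on the $O(\Lambda)$-orbit of $P$. It is smooth for a dense set of $P$.
\end{enumerate}
\end{Fac}

By definition, $\Phi(P)$ is $X_P$ rescaled to diameter one.

Any $P'\in\Gr$ is the graph of a linear map $P\to P^\perp$ of norm less than one. Its singular value decomposition gives an orthonormal basis $u_1,u_2,u_3$ of $P$, orthogonal vectors $v_j\in P^\perp$ with $v_j^2=-1$, and numbers $r_j\ge0$ such that
\begin{equation}\label{svd}
P'=\langle\,\cosh r_j\,u_j+\sinh r_j\,v_j\mid j=1,2,3\,\rangle .
\end{equation}
The invariant Riemannian distance on $\Gr$ is $\dist(P,P')=(r_1^2+r_2^2+r_3^2)^{1/2}$.

We call $P$ and $P'$ \emph{adjacent} if they share a $2$-plane $W$. In this case $P=W\oplus\R\kappa$ and $P'=W\oplus\R\kappa'$, for unit vectors with $(\kappa,\kappa')=\cosh\dist(P,P')$.

\subsection{Geometric meaning of the boundary}\label{boundary}

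We recall the definitions of \cite[\S\S6.1, 6.2]{OO}. The symbol $V_j$ denotes a rational isotropic subspace of $\Lambda_\R$ of dimension $j$. Any basis of $V_3\cap\Lambda$ extends to a splitting $\Lambda=U^{\oplus3}\oplus L$, where $U$ is the hyperbolic plane and
\[
L\simeq(V_3^\perp\cap\Lambda)/(V_3\cap\Lambda)
\]
is even, unimodular and definite of rank $16$. So there are two $O(\Lambda)$-orbits of flags $V_1\subset V_2\subset V_3$: \emph{type $1$}, with $L\simeq\Gamma_{16}$, and \emph{type $2$}, with $L\simeq E_8^{\oplus2}$.

The compact metrizable space $\Mbar$ contains $\M$ as a dense open subset. It has the following six boundary strata. The assigned spaces are always rescaled to diameter one.

\begin{itemize}
\item $\M(a)$ parametrizes positive definite $2$-planes $W\subset V_1^\perp/V_1$. Lift $W$ to $V_1^\perp$, and take a marked K3 surface $X$ with this period plane on which a generator $e$ of $V_1\cap\Lambda$ is nef. Then $e$ is the fiber class of an elliptic fibration $\pi\colon X\to B\simeq\mathbb P^1$. On the set $B^o$ of regular values, the \emph{McLean metric} is the K\"ahler metric with area form $\omega_B=\pi_*m$. Its completion is the compact space $B$, and this is the value of $\Phi$.
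\item $\M(b_1)$ and $\M(b_2)$ parametrize inner products on $V_3$ up to scale, for $V_3$ of type $1$ and $2$ respectively. On $\M(b_1)$, the value of $\Phi$ is the flat torus $V_3/(V_3\cap\Lambda)$ divided by $\pm1$.
\item $\M(c_1)$ and $\M(c_2)$ likewise parametrize inner products on $V_3/V_1$. On $\M(c_1)$, the value of $\Phi$ is the corresponding flat $2$-torus divided by $\pm1$.
\item $\M(d)$ is a point. There, and on $\M(b_2)$ and $\M(c_2)$, the value of $\Phi$ is the unit segment.
\end{itemize}

\subsection{Siegel sequences}\label{siegel}

A \emph{frame} consists of vectors $e_j,f_j\in\Lambda_\Q$ $(j=1,2,3)$ with $(e_j,e_k)=(f_j,f_k)=0$ and $(e_j,f_k)=2\delta_{jk}$. It determines the flag $V_j=\langle e_1,\dots,e_j\rangle$, the unipotent radical $N\subset O(\Lambda_\R)$ of the stabilizer of this flag, and the base point
\[
P_0=\langle e_1+f_1,\,e_2+f_2,\,e_3+f_3\rangle .
\]
For $t_j>0$, let $a(t_1,t_2,t_3)$ act by $e_j\mapsto t_je_j$ and $f_j\mapsto t_j^{-1}f_j$, and trivially on the orthogonal complement of the frame. The simple roots are
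\[
\alpha_1=t_1/t_2,\qquad\alpha_2=t_2/t_3,\qquad\alpha_3=t_3 .
\]
A \emph{Siegel sequence} is a sequence $P_i=n_ia_iP_0$ $(i\ge1)$ such that $n_i$ converges in $N$ and each $\alpha_j(a_i)$ converges in $(0,\infty]$. We put $I=\{j\mid\alpha_j(a_i)\to\infty\}$.

The next statement is reduction theory together with the definition of the Satake topology, written out for our group.

\begin{Fac}[{\cite{Sat}, \cite[\S\S III.2, III.3]{BJ}}]\label{reduction}
Fix one frame of each type. Then every sequence in $\M$ has a subsequence represented by a Siegel sequence for one of the two frames.

For any frame, a Siegel sequence converges in $\Mbar$, to the following point.
\begin{itemize}
\item If $I=\emptyset$, to the point $\lim P_i$ of $\M$.
\item If $I=\{1\}$, to the point $\lim n_ia_i\langle e_2+f_2,e_3+f_3\rangle \bmod V_1$ of $\M(a)$.
\item If $I=\{3\}$, to a point of $\M(b_1)$ or $\M(b_2)$. It is the limit, up to scale, of the inner products on $V_3$ making $n_ia_ie_1,n_ia_ie_2,n_ia_ie_3$ orthonormal.
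\item If $I=\{1,3\}$, to the point of $\M(c_1)$ or $\M(c_2)$ obtained in the same way from $n_ia_ie_2,n_ia_ie_3\in V_3/V_1$.
\item If $2\in I$, to $\M(d)$.
\end{itemize}
\end{Fac}

For isotropic $e$ and $k\perp e$, we use the Eichler transvection
\[
E(e,k)x=x+(x,k)e-(x,e)k-\tfrac12k^2(x,e)e .
\]
If an isometry $a$ satisfies $ae=te$ and $ak=k$, then
\begin{equation}\label{contract}
a^{-1}E(e,k)\,a=E(e,k/t).
\end{equation}

\section{Uniform continuity of the geometric realization map}

In this section we prove Theorem \ref{I}.

\subsection{Preparing elementary estimates}

A closed subset of $X_P$ is called \emph{thin} if it is the union of the singular points and finitely many submanifolds of dimension at most two. Balls are closed. Unless indicated otherwise, double integrals are taken with respect to $m\times m$.

The first lemma consists of the Bishop-Gromov inequality and the segment inequality \cite[Theorem 2.11]{CC}. We recall the proof in order to cover orbifolds (cf.\ \cite{Bor}).

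\begin{Lem}\label{seg}
Let $(Y,g)$ be a rescaling of $X_P$, with distance $d$, diameter $D$ and normalized volume measure $m$.
\begin{enumerate}
\item A ball of radius $\rho$ has measure at least $\min\{1,\rho/D\}^4$. In particular, $d\ge D/2$ on a subset of $Y\times Y$ of measure at least $4^{-8}$.
\item Let $Y^o$ be the complement of a thin set and $h\ge0$ a continuous function on it. Let $d'$ be a pseudodistance on $Y^o$ such that $d'(x,y)\le\int_\gamma(1+h)$ for every path $\gamma\subset Y^o$ from $x$ to $y$. Then
\[
\iint(d'-d)_+\le16D\int h\,dm .
\]
\end{enumerate}
\end{Lem}

\begin{proof}
The link of a singular point has diameter less than $\pi$, so no minimizing geodesic has a singular point in its interior. Hence the usual comparison in polar coordinates applies at a regular point $x$. Off the cut locus, which has measure zero, there is a unique minimizing geodesic $\gamma_{xy}\colon[0,1]\to Y$ from $x$ to $y$. For $0<t\le1$, the map $y\mapsto\gamma_{xy}(t)$ is injective there, with Jacobian at least $t^4$.

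Taking $t=\rho/D$ gives the first claim of (i) for regular centers, and then for all centers by continuity. For the second claim, use the balls of radius $D/4$ about two points at distance $D$.

For (ii), note that almost every $\gamma_{xy}$ stays in $Y^o$, since the geodesic cone from $x$ over a thin set has dimension at most three. Thus
\[
(d'-d)_+(x,y)\le D\int_0^1h(\gamma_{xy}(t))\,dt
\]
almost everywhere. For $t\ge1/2$, the Jacobian bound gives $\iint h(\gamma_{xy}(t))\le16\int h\,dm$. For $t\le1/2$, exchange $x$ and $y$.
\end{proof}

The second lemma is a form of a standard principle for doubling spaces (cf.\ \cite[\S3]{Stu}).

\begin{Lem}\label{L1}
Let $d,d'$ be bounded measurable pseudodistances on a probability space $(Y,m)$. Suppose that all balls of radius $\rho$, for $d$ and for $d'$, have measure at least $v$. If $\iint|d-d'|<\rho v^2$, then $\dGH((Y,d),(Y,d'))\le4\rho$.
\end{Lem}

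\begin{proof}
Let $G$ be the set of $x$ with $\int|d-d'|(x,z)\,dm(z)\le\rho v$. Its complement has measure less than $v$, so $G$ is $\rho$-dense for both $d$ and $d'$. For $x,y\in G$ and $d(x,z)\le\rho$,
\[
d'(x,y)\le d'(x,z)+d'(y,z)\le d(x,y)+2\rho+|d-d'|(x,z)+|d-d'|(y,z).
\]
Averaging over these $z$ gives $d'(x,y)\le d(x,y)+4\rho$. By symmetry, $|d-d'|\le4\rho$ on $G\times G$. Hence $\dGH\le\rho+2\rho+\rho$.
\end{proof}

\subsection{Comparison of two Ricci-flat metrics}

\begin{Prop}\label{adjacent}
Let $P,P'$ be adjacent, at distance $r$. Then $(X_P,g)$ and $(X_{P'},g')$ contain a common open subset $X^o$, with thin complement in each, on which they have the same normalized volume measure $m$. Moreover, there is a continuous $h\ge0$ on $X^o$ with
\[
(1+h)^{-2}g\le g'\le(1+h)^2g,\qquad\int h\,dm\le2\sinh(r/2).
\]
\end{Prop}

\begin{proof}
Write $P=W\oplus\R\kappa$ and $P'=W\oplus\R\kappa'$ with $(\kappa,\kappa')=\cosh r$. Take $X$ with period plane $W$ on which $\kappa$ is nef.

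If $(\kappa',C)<0$ for a $(-2)$-curve $C$, replace $\kappa'$ by its reflection $\kappa'+(\kappa',C)C$. This does not change $X_{P'}$, and does not increase $(\kappa,\kappa')$ because $(\kappa,C)\ge0$. It lowers by one the finite number of walls strictly separating $\kappa'$ from the K\"ahler cone. After finitely many steps, $\kappa'$ is also nef on $X$, and $(\kappa,\kappa')\le\cosh r$.

Let $\omega,\omega'$ be the Ricci-flat forms in $\kappa,\kappa'$. Let $X^o$ be the complement of the curves contracted by either class. On $X$, both forms are closed positive currents with continuous local potentials. So their product in the sense of \cite{BT} is a positive measure of mass $(\kappa,\kappa')$, and
\[
\int_{X^o}\omega\wedge\omega'\le\cosh r .
\]

Since $\omega^2=\omega'^2=m$, the eigenvalues of $\omega'$ with respect to $\omega$ are $\sigma^2$ and $\sigma^{-2}$ for a function $\sigma\ge1$. Then $2\,\omega\wedge\omega'=(\sigma^2+\sigma^{-2})\,m$, which gives
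\[
\int(\sigma-\sigma^{-1})^2\,dm\le2\cosh r-2=4\sinh^2(r/2).
\]
Take $h=\sigma-1\le\sigma-\sigma^{-1}$ and apply the Cauchy-Schwarz inequality.
\end{proof}

\begin{Thm}\label{holder}
For all $P,P'\in\Gr$, we have $\dGH(\Phi(P),\Phi(P'))\le48\dist(P,P')^{1/9}$.
\end{Thm}

\begin{proof}
Change the three vectors in \eqref{svd} one at a time. It then suffices to prove the bound $16r^{1/9}$ for adjacent planes at distance $r>0$. We may assume $\rho:=2r^{1/9}\le1$, since otherwise the bound is trivial.

Rescale $g$ and $g'$ by a common factor so that their diameters satisfy, say, $D'\le D=1$. Proposition \ref{adjacent} and Lemma \ref{seg}(ii), applied to each metric in turn, give
\[
\iint|d-d'|\le64\sinh(r/2)\le64r<\rho^9 .
\]
By Lemma \ref{seg}(i), we can apply Lemma \ref{L1} on $X^o$ with $v=\rho^4$. So the two spaces are within $4\rho$ of each other.

In particular $1-D'\le8\rho$. Rescaling the second space to diameter one therefore moves it by at most $4\rho$. The total is $8\rho=16r^{1/9}$.
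\end{proof}

\section{Adiabatic limit of a fixed elliptic K3 surface}\label{adiabatic}

The next statement is known, in much finer forms, from \cite{GW,GTZ1,GTZ2,CVZ}. We need only Gromov-Hausdorff convergence, which has a direct proof.

\begin{Prop}\label{elliptic}
Let $\pi\colon X\to B$ be a smooth elliptic K3 surface with fiber class $e$. Let $\theta$ be a K\"ahler form with $(e,[\theta])=1$, and let $\omega_s$ be the Ricci-flat form in $e+s[\theta]$. As $s\to+0$, the spaces $(X,\omega_s)$ converge to $(B,\omega_B)$ in the Gromov-Hausdorff sense.
\end{Prop}

\begin{proof}
On $X^o=\pi^{-1}(B^o)$, put $\omega_0=\pi^*\omega_B$. For $s\ge0$, let $g_s$ be the symmetric tensor associated with $\omega_s$. Let $d_s$ be the distance of $g_s$ for $s>0$, and let $d_0$ be the pullback of the distance of $B$.

The function $u=u_s=\operatorname{tr}_{\omega_s}\omega_0$ is positive on $X^o$, and $\omega_0\le u\,\omega_s$. The fibers have $\omega_s$-area $s$, the base has area one, and $\omega_s^2=(2s+s^2[\theta]^2)\,m$. Hence
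\begin{equation}\label{first}
\int u\,dm=\frac{2\int\omega_s\wedge\omega_0}{2s+s^2[\theta]^2}=\frac{2s}{2s+s^2[\theta]^2}\le1 .
\end{equation}

\medskip\noindent\textbf{Step 1} ($u\to1$ in measure)\textbf{.}
On each smooth fiber, solve the Poisson equation for the function $\psi$ of mean zero which makes the restriction of $\theta+\sqrt{-1}\partial\bar\partial\psi$ translation invariant. This defines a smooth function $\psi$ on $X^o$.

Given a compact set $K\subset B^o$, choose $\chi\in C_c^\infty(B^o)$ with $0\le\chi\le1$ and $\chi=1$ on $K$. The form $\theta+\sqrt{-1}\partial\bar\partial((\pi^*\chi)\psi)$ is positive along the smooth fibers, and equals $\theta$ away from $\pi^{-1}(\operatorname{supp}\chi)$. Adding a large multiple of the pullback of a K\"ahler form on $\mathbb P^1$, we get a K\"ahler form $\theta_K$ with $(e,[\theta_K])=1$.

Holomorphic $1$-forms on an elliptic curve are translation invariant. So $m$ disintegrates over $\omega_B$ into the invariant probability measures of the fibers. This means $\omega_0\wedge\theta_K=m$ over $K$. Since $u^{-1}\omega_0\le\omega_s$,
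\begin{equation}\label{second}
\int_{\pi^{-1}(K)}u^{-1}\,dm\le\int_X\omega_s\wedge\theta_K=1+s([\theta],[\theta_K]).
\end{equation}
Adding \eqref{first} and \eqref{second}, we obtain
\[
\limsup_{s\to0}\int_{\pi^{-1}(K)}\frac{(u-1)^2}{u}\,dm\le2-2\,m(\pi^{-1}(K)).
\]
Letting $K$ exhaust $B^o$ shows that $u\to1$ in measure.

\medskip\noindent\textbf{Step 2} ($\omega_s\to\omega_0$ in $L^1$)\textbf{.}
Write $\omega_s=u^{-1}\omega_0+\beta_s$ with $\beta_s\ge0$. The probability measure $\mu=\omega_0\wedge\theta$ is absolutely continuous with respect to $m$, and
\[
\int u^{-1}\,d\mu+\int\beta_s\wedge\theta=1+s[\theta]^2 .
\]
By Step 1 and Fatou's lemma, the first term has lower limit at least $1$. Hence it tends to $1$, and the second term tends to $0$. Scheff\'e's lemma gives $u^{-1}\to1$ in $L^1(\mu)$. Thus $\int|g_s-g_0|\,dm\to0$, where the norm is that of $\theta$.

\medskip\noindent\textbf{Step 3} (Upper bound for distances)\textbf{.}
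Fix $\epsilon>0$ and $x,y\in X^o$. As the fibers are connected, there is a smooth path $\gamma\colon[0,1]\to X^o$ from $x$ to $y$ with $g_0$-length less than $d_0(x,y)+\epsilon$. Using the metric $\theta$, set
\[
\gamma_{\xi,\zeta}(t)=\exp_{\gamma(t)}((1-t)\xi+t\zeta)
\]
for small parallel vector fields $\xi,\zeta$ along $\gamma$. The pairs of endpoints parametrize a neighborhood of $(x,y)$. By continuity, the $g_0$-length of $\gamma_{\xi,\zeta}$ exceeds the $d_0$-distance of its endpoints by less than $\epsilon$.

One of $t$ and $1-t$ is at least $1/2$. So the image of $d\xi\,d\zeta$ under $(\xi,\zeta)\mapsto\gamma_{\xi,\zeta}(t)$ is bounded by a multiple of $m$, uniformly in $t$. Therefore
\[
\int\bigl|\operatorname{length}_{g_s}\gamma_{\xi,\zeta}-\operatorname{length}_{g_0}\gamma_{\xi,\zeta}\bigr|\,d\xi\,d\zeta
\le C\int|g_s-g_0|^{1/2}\,dm\longrightarrow0 .
\]
Within our neighborhood, the measure of $\{d_s>d_0+2\epsilon\}$ thus tends to zero. Finitely many such neighborhoods cover any compact subset of $X^o\times X^o$. Hence $(d_s-d_0)_+\to0$ in measure.

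By the second claim of Lemma \ref{seg}(i), the diameters of $(X,d_s)$ are then bounded as $s\to0$. So $\iint(d_s-d_0)_+\to0$.

\medskip\noindent\textbf{Step 4} (Lower bound and conclusion)\textbf{.}
Put $h=(\sqrt u-1)_+$, so that $g_0\le(1+h)^2g_s$. This function tends to $0$ in measure and is bounded in $L^2(m)$ by \eqref{first}. Hence $\int h\,dm\to0$, and Lemma \ref{seg}(ii) gives $\iint(d_0-d_s)_+\to0$.

For fixed $\rho$, the balls of radius $\rho$ have measure bounded below independently of $s$. For $d_s$ this is Lemma \ref{seg}(i), and for $d_0$ it follows from the compactness of $B$. Lemma \ref{L1} completes the proof.
\end{proof}

\section{Collapsing to the segment}\label{segment}

Here we show that the collapse of flat Kummer orbifolds to a segment survives a \emph{bounded} change of the K\"ahler class. The following lemma can also be deduced from \cite{Hon} and \cite{SW}.

\begin{Lem}\label{tree}
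Let $Z$ be a Gromov-Hausdorff limit of closed simply connected Ricci-flat $4$-manifolds $M_i$ of diameter one. If $Z$ is the image of a rectifiable path, then $Z$ is the unit segment.
\end{Lem}

\begin{proof}
Realize the convergence as Hausdorff convergence in a compact metric space $\mathcal Z$. Suppose that $c\colon S^1\to Z$ is a topological embedding, where $S^1\subset\C$ is the unit circle.

By the Tietze theorem and approximation, there is a Lipschitz map $F\colon\mathcal Z\to\C$ with $|F(c(z))-z|<1/2$ on $S^1$. The set $F(Z)$ has area zero. After a small translation of $F$, we may thus assume $0\notin F(Z)$. Then $F$ has no zero on $M_i$ for large $i$. But $M_i$ contains a broken geodesic loop uniformly close to $c$, whose image under $F$ winds once around $0$. This contradicts $\pi_1(M_i)=1$.

So the geodesic space $Z$ contains no circle, that is, it is a real tree. Let $[p,q]$ be a diameter. If $Z\ne[p,q]$, a branch leaves $[p,q]$ at an interior point. A point $x$ on this branch, at distance $\delta$ from $[p,q]$, satisfies
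\[
d(p,x)+d(x,q)-d(p,q)=2\delta .
\]

In a complete $4$-manifold with $\mathrm{Ric}\ge0$, the Abresch-Gromoll inequality \cite[Proposition 2.3]{AG} bounds the left side by $8(\delta^4/\ell)^{1/3}$. Here $\delta$ is the distance from $x$ to a minimizing geodesic from $p$ to $q$, and $\ell=\min\{d(p,x),d(q,x)\}\ge2\delta$. This bound passes to $Z$, because $[p,q]$ is the only geodesic from $p$ to $q$. For small $\delta$ we get a contradiction.
\end{proof}

Let $T=\R^4/\Z^4$, and let $w_1,\dots,w_4$ be the standard basis of $\Z^4$.

\begin{Prop}\label{bounded}
Let $g_i$ be flat metrics on $T$ for which $|w_1|$ is bounded, $\epsilon_i:=|w_2|+|w_3|+|w_4|\to0$, and $(T,g_i)/\{\pm1\}$ has diameter at least $1/2$. Suppose that $X_{Q_i}$ is a rescaling of $(T,g_i)/\{\pm1\}$. If $Q_i'$ is adjacent to $Q_i$ and $\dist(Q_i,Q_i')$ is bounded, then $\Phi(Q_i')$ converges to the unit segment.
\end{Prop}

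\begin{proof}
We drop the index $i$, and write $C$ for constants independent of it. Apply Proposition \ref{adjacent}, and rescale both metrics by a common factor so that $g$ is the given flat metric. Then $\int h\,dm\le C$.

The diameter $D'$ of $g'$ is bounded below. Indeed, Lemma \ref{seg}(i) for $g$ and Lemma \ref{seg}(ii) for $g'$ give
\[
4^{-9}\le\iint d\le D'+16D'\int h\,dm\le CD'.
\]

For $x\in T$ and $w\in\R^4$, let $L(x,w)$ be the $g'$-length of the image of the straight path from $x$ to $x+w$. For fixed $w$ and almost all $x$, this image lies in $X^o$. By translation invariance of Lebesgue measure,
\begin{equation}\label{length}
\int_TL(x,w)\,dx\le|w|\int(1+h)\,dm\le C|w| .
\end{equation}

Let $\gamma_x$ be the image of the path from $x$ to $x+w_1$. If $y=x+\sum_jy_jw_j$ with $0\le y_j\le1$, then
\[
d'(y,\gamma_x)\le L(x+y_1w_1,\ y_2w_2+y_3w_3+y_4w_4).
\]
Integrating over $x$ and the $y_j$, we get $\int_T\int_Td'(y,\gamma_x)\,dy\,dx\le C\epsilon$ from \eqref{length}. By Markov's inequality there is an $x$ with both
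\[
L(x,w_1)\le C\qquad\text{and}\qquad\int d'(y,\gamma_x)\,dm(y)\le C\epsilon .
\]
Since $D'$ is bounded below, such bounds still hold in $\Phi(Q')$. If a point of $\Phi(Q')$ is at distance $2\rho$ from $\gamma_x$, then the last integral is at least $\rho^5$ by Lemma \ref{seg}(i). So the spaces $\Phi(Q_i')$ contain paths of bounded length which become dense as $i\to\infty$.

By Theorem \ref{holder} and Fact \ref{K3}(iii), there are smooth Ricci-flat K3 surfaces $M_i$ of diameter one with $\dGH(M_i,\Phi(Q_i'))\to0$. The sequence is precompact by Gromov's theorem. Each of its limits is the image of a rectifiable path, by the Arzel\`a-Ascoli theorem. Now apply Lemma \ref{tree}.
\end{proof}

\section{General K\"ahler K3 surfaces case}

\subsection{Two frames from flat Kummer orbifolds}\label{kummer}

We recall some standard facts \cite[\S VIII.5]{BHPV}. The linear complex structures on $T$ with the standard orientation form a connected, simply connected family, so we can mark their Kummer surfaces simultaneously. Then $H^2(T,\Z)$, with its form doubled, is a primitive sublattice $H\subset\Lambda$. It is the orthogonal complement of the sixteen exceptional classes $c_p$, $p\in T[2]$. If $Q\subset H_\R$ is the space of self-dual classes of a flat metric $g$, then $X_Q$ is $(T,g)/\{\pm1\}$ up to scale.

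Write $dx_{jk}=dx_j\wedge dx_k$. We define two frames in $H$ by
\[
e_1=dx_{12},\quad f_1=dx_{34},\qquad e_2=dx_{13},\quad f_2=dx_{42},
\]
together with $(e_3,f_3)=(dx_{23},dx_{14})$ for the \emph{first} frame, and $(e_3,f_3)=(dx_{14},dx_{23})$ for the \emph{second}.

\begin{Lem}\label{types}
The first frame has type $1$ and the second has type $2$.
\end{Lem}

\begin{proof}
Regard the lattice $L$ of \S\ref{boundary} as an overlattice of $\bigoplus_p\Z c_p$. Let $S\subset T$ be the translate of a $2$-dimensional subtorus by a point of $T[2]$, and let $[S]\in H$ be its class. For a complex structure making $S$ a complex curve, the strict transform of $S/\{\pm1\}$ has class $\frac12([S]-\sum_{p\in S}c_p)$. So whenever $[S]\in V_3$, the vector $\frac12\sum_{p\in S}c_p$ is a root of $L$.

For the first frame, this applies to every $S$ tangent to $\partial/\partial x_4$. Any two points of $T[2]$ lie on such an $S$. Hence all sixteen roots $c_p$ lie in one irreducible component of the root system of $L$, and $L\not\simeq E_8^{\oplus2}$.

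For the second frame, it applies to every $S$ inside $\{x_1=0\}$ or $\{x_1=\frac12\}$. Each of these two sets meets $T[2]$ in a copy of $\mathbb F_2^3$. The indicator functions of the affine planes in $\mathbb F_2^3$ span the $2^4$ affine functions. So each set yields an overlattice of $\langle-2\rangle^{\oplus8}$ of index $2^4$, which is even unimodular of rank $8$. Hence $L\simeq E_8^{\oplus2}$.
\end{proof}

Let $N_H\subset N$ be the subgroup acting trivially on $H^\perp$. Under the covering $\wedge^2\colon SL(4,\R)\to SO_0(3,3)$, an element $\nu\in N_H$ comes from a unipotent substitution
\[
dx_j\mapsto\vartheta_j\in dx_j+\langle dx_1,\dots,dx_{j-1}\rangle .
\]
Similarly $a=a(t_1,t_2,t_3)$ comes from $dx_j\mapsto\ell_j\,dx_j$, with $\ell_j>0$ and $\ell_1\ell_2\ell_3\ell_4=1$. As $P_0$ is the self-dual space of $\sum dx_j^2$, the plane $\nu aP_0$ is the self-dual space of
\begin{equation}\label{flat}
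g=\sum_{j=1}^4(\ell_j/\ell_1)^2\,\vartheta_j^2 .
\end{equation}
We have $t_1=\ell_1\ell_2$ and $t_2=\ell_1\ell_3$. Also $t_3=\ell_2\ell_3$ for the first frame and $t_3=\ell_1\ell_4$ for the second. Therefore
\begin{equation}\label{ratios}
\Bigl(\frac{\ell_1}{\ell_2},\frac{\ell_2}{\ell_3},\frac{\ell_3}{\ell_4}\Bigr)=
\begin{cases}
(\alpha_2,\ \alpha_1,\ \alpha_2\alpha_3^2)&\text{for the first frame,}\\
(\alpha_2\alpha_3^2,\ \alpha_1,\ \alpha_2)&\text{for the second frame.}
\end{cases}
\end{equation}

\subsection{Proof of the continuity}

\begin{Thm}\label{main}
The map $\Phi\colon\Mbar\to{\it CMet}_1$ is continuous.
\end{Thm}

\begin{proof}
Since $\M$ is dense, a diagonal argument reduces the claim to convergent sequences whose terms lie in $\M$. By Fact \ref{reduction} and Lemma \ref{types}, it suffices to treat a Siegel sequence $P_i=n_ia_iP_0$ for one of the two frames above. Let $x\in\Mbar$ be its limit. We must show $\Phi(P_i)\to\Phi(x)$. The index $i$ is often omitted.

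\medskip\noindent\textbf{Case 1} ($I=\emptyset$)\textbf{.}
This follows from Theorem \ref{holder}.

\medskip\noindent\textbf{Case 2} ($I=\{1\}$)\textbf{.}
Here $t_1\to\infty$, while $t_2$ and $t_3$ have positive limits. Write $n=\nu E(e_1,k)$, where $\nu$ fixes $e_1,f_1$ and $k\perp e_1,f_1$. Both $\nu$ and $k$ converge. By \eqref{contract},
\[
a(t_1,1,1)^{-1}P_i=\nu\,E(e_1,k/t_1)\,a(1,t_2,t_3)P_0\longrightarrow\R(e_1+f_1)\oplus W,
\]
where $W\perp e_1,f_1$ is a plane representing $x\in\M(a)$. Put $s=2t_1^{-2}$. Then the distance from $P_i$ to $\R(e_1+\frac s2f_1)\oplus W$ tends to zero.

Let $X$ be the elliptic K3 surface with period plane $W$ and fiber class $e_1$, and take $\theta$ as in Proposition \ref{elliptic}. The squares of $e_1+\frac s2f_1$ and $e_1+s[\theta]$, and their product, all equal $2s+O(s^2)$. Hence the distance from $P_i$ to $\R(e_1+s[\theta])\oplus W$ also tends to zero. Theorem \ref{holder} and Proposition \ref{elliptic} give $\Phi(P_i)\to\Phi(x)$.

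\medskip
In the remaining cases $I$ contains $2$ or $3$, so $t_1,t_2\to\infty$. Define $k_j\in H_\R^\perp$ by $n^{-1}y=y-\sum_j(y,k_j)e_j$ for $y\in H_\R^\perp$. Then
\[
n=\nu\,E(e_3,k_3)E(e_2,k_2)E(e_1,k_1)
\]
with $\nu\in N_H$, and $\nu,k_1,k_2,k_3$ all converge. Put
\[
Q_i=\nu aP_0,\qquad Q_i'=\nu a\,E(e_3,k_3/t_3)P_0 .
\]
By \eqref{contract}, $\dist(P_i,Q_i')\to0$. The planes $Q_i$ and $Q_i'$ are adjacent, because $E(e_3,k_3/t_3)$ fixes $e_1+f_1$ and $e_2+f_2$. Their distance is bounded, and tends to zero if $3\in I$. Finally, $X_{Q_i}$ is the Kummer orbifold of the flat metric \eqref{flat}, up to scale.

\medskip\noindent\textbf{Case 3} (first frame, and $I=\{3\}$ or $\{1,3\}$)\textbf{.}
By Theorem \ref{holder} we may replace $P_i$ by $Q_i$. Put $q=3$ if $I=\{3\}$, and $q=2$ if $I=\{1,3\}$.

By \eqref{ratios}, $\ell_j/\ell_1$ has a positive limit for $j\le q$ and tends to zero for $j>q$. So the tensors \eqref{flat} converge to the pullback of a flat metric on the torus $T^q$ with coordinates $x_1,\dots,x_q$. Hence $\Phi(Q_i)$ converges to the rescaling of $T^q/\{\pm1\}$.

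It remains to recognize this torus. The map $\xi\mapsto\iota_\xi(dx_1\wedge dx_2\wedge dx_3)$ identifies $\Z^3$ with $V_3\cap\Lambda$, and $\R\,\partial/\partial x_3$ with $V_1$. It sends the basis dual to $(\ell_1\vartheta_1,\ell_2\vartheta_2,\ell_3\vartheta_3)$ to
\[
(\ell_1\ell_2\ell_3)^{-1}(nae_3,\,-nae_2,\,nae_1).
\]
By Fact \ref{reduction}, $T^q$ is therefore the flat torus attached to $x$, up to scale.

\medskip\noindent\textbf{Case 4} (all other cases)\textbf{.}
Either $2\in I$, or we have the second frame and $3\in I$. So $\Phi(x)$ is the unit segment. By \eqref{ratios}, $\ell_j/\ell_1\to0$ for $j\ge2$. Since $\vartheta_1=dx_1$, the metrics \eqref{flat} satisfy the hypotheses of Proposition \ref{bounded}. Thus $\Phi(Q_i')$ converges to the unit segment, and so does $\Phi(P_i)$ by Theorem \ref{holder}.
\end{proof}

\section{Algebraic K3 surfaces case}\label{alg}

Fix a primitive $\lambda\in\Lambda$ with $\lambda^2=2d$. We recall the definitions of \cite[Chapter 4]{OO}. A point of $\F$ is represented by a period plane $W\subset\lambda^\perp$, and $\Phi_{\rm alg}(W)=\Phi(W\oplus\R\lambda)$.

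The boundary of $\Fbar$ has two kinds of strata. A rational isotropic line $l=\R e\subset\lambda^\perp$ gives a stratum $\F(l)$. Its points $[e,v]$ are the positive lines $\R v$ in $(l^\perp\cap\lambda^\perp)/l$, and $\Phi_{\rm alg}([e,v])$ is the value of $\Phi$ at the point $\langle v,\lambda\rangle$ of $\M(a)$. A rational isotropic plane $p\subset\lambda^\perp$ gives a point $\F(p)$, where $\Phi_{\rm alg}$ is the unit segment.

\begin{Thm}\label{mainalg}
The map $\Phi_{\rm alg}\colon\Fbar\to{\it CMet}_1$ is continuous.
\end{Thm}

\begin{proof}
As before, it suffices to consider Siegel sequences, now for $O(\lambda^\perp)$ \cite{Sat,BJ}. They have the form
\[
W_i=n_ia_i\langle e_1+f_1,e_2+f_2\rangle,\qquad a_i=a(t_1,t_2,1).
\]
Here $e_1,f_1,e_2,f_2\in\lambda^\perp$ satisfy the relations of a frame, and $t_1/t_2$ and $t_2$ converge in $(0,\infty]$. The $n_i$ converge in the unipotent radical of the stabilizer of $V_1\subset V_2$ in $O(\lambda_\R^\perp)$.

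The limit of $W_i$ lies in $\F$ if $t_1$ is bounded, and is $\F(V_2)$ if $t_2\to\infty$. Otherwise it is $[e_1,v]$ with $v=\lim n_ia_i(e_2+f_2)$.

The space $\langle e_1,f_1,e_2,f_2\rangle^\perp$ has signature $(1,17)$ and contains a nonzero rational isotropic vector $e_3$. Then $\langle e_3,\lambda\rangle$ is a rational hyperbolic plane, in which we choose $f_3$ so as to complete the frame. We have $\R\lambda=\R(t_3e_3+t_3^{-1}f_3)$ for a constant $t_3>0$.

So $W_i\oplus\R\lambda=n_i\,a(t_1,t_2,t_3)P_0$ is a Siegel sequence in the sense of \S\ref{siegel}. The three possibilities above become $I=\emptyset$, $2\in I$ and $I=\{1\}$, respectively. In each of them, Fact \ref{reduction} shows that the value of $\Phi$ at $\lim(W_i\oplus\R\lambda)$ is the value of $\Phi_{\rm alg}$ at $\lim W_i$. Now apply Theorem \ref{main}.
\end{proof}

This completes the proof of Theorem \ref{II}, and so of Theorem \ref{A}. We also recover the main application in \cite{OO}.

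\begin{Cor}[{\cite[Corollary VI]{OO}}]
Let $(\mathcal X_t,\mathcal L_t)$, $0<|t|<1$, be a holomorphic family of polarized K3 surfaces of degree $2d$, possibly with ADE singularities, which is of type III. As $t\to0$, the Ricci-flat metrics of diameter one converge to a sphere with a McLean metric.
\end{Cor}

\begin{proof}
After a finite base change, the monodromy is $E(e,\delta)$ for some $e,\delta\in\lambda^\perp$, with $e$ primitive isotropic and $\delta^2>0$ \cite[\S1]{FS}. Choose an isotropic $f\perp\lambda,\delta$ with $(e,f)=2$.

Write $t=\exp(2\pi\sqrt{-1}z)$ with $0\le\mathrm{Re}\,z<1$. By the nilpotent orbit theorem \cite{Sch}, the period of $\mathcal X_t$ is $E(e,\xi+\sqrt{-1}\eta)f$, for real vectors $\xi,\eta\perp e,f,\lambda$ with $\xi+\sqrt{-1}\eta=z\delta+O(1)$. The period plane is thus $E(e,\xi)\langle\eta^2e+f,\ \eta\rangle$.

Here $\xi$ is bounded, $\eta^2\to\infty$ and $\R\eta\to\R\delta$. So the periods converge to $[e,\delta]\in\F(\R e)$, and Theorem \ref{mainalg} applies.
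\end{proof}

\subsection*{Summary of Notations}
\begin{itemize}
\item $X_P$, $m$: the Ricci-flat orbifold with period $P$, and its normalized volume (Fact \ref{K3})
\item $\dist$: the invariant distance on $\Gr$ (after \eqref{svd})
\item $\Phi$, $\Phi_{\rm alg}$: the geometric realization maps (\S\ref{boundary}, \S\ref{alg})
\item $N$, $a(t_1,t_2,t_3)$, $\alpha_j$, $I$: the data of a Siegel sequence (\S\ref{siegel})
\item $E(e,k)$: the Eichler transvection (\S\ref{siegel})
\item $H$: the second cohomology of the $4$-torus, inside $\Lambda$ (\S\ref{kummer})
\end{itemize}

\end{document}
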